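\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Eq}{\mathit{Eq}}
\newcommand{\ND}{\mathit{ND}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
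\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vh}{\mathbf{h}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vzero}{\mathbf{0}}
\newcommand{\vxi}{\boldsymbol{\xi}}

\begin{document}

\title[Prescribed dense and nondense orbits in $\mathbb{T}^d$]{Prescribed dense and nondense orbits in $\mathbb{T}^d$ and short sums of linear recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given two arbitrary families $\mathcal{S}$ and $\mathcal{T}$ of ergodic endomorphisms of $\mathbb{T}^d$, we determine when some point has a dense orbit under every member of $\mathcal{S}$ and under no member of $\mathcal{T}$. This happens if and only if no member of $\mathcal{S}$ has a common power with a member of $\mathcal{T}$, and then such points have full Hausdorff dimension in every open set. If $\mathcal{S}$ is finite, and for many infinite families as well, the dense orbits can be taken to be uniformly distributed. This proves a conjecture of Bergelson, Einsiedler and Tseng for tori, without assuming commutativity or hyperbolicity.
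\end{abstract}

\maketitle

\section{Introduction}
For a single ergodic endomorphism $T$ of the torus $\T^d$, it is well understood how large the sets of typical and exceptional points are. The set $\Eq(T)$ of points with a uniformly distributed forward orbit has full measure, and so does the larger set $D(T)$ of points with a dense forward orbit. The complement $\ND(T)$ of $D(T)$ is winning for Schmidt's game \cite{Dani, BFK}, and hence has full Hausdorff dimension. Both kinds of largeness survive countable intersections. However, neither of them says anything about a mixed intersection, in which the orbit has to be dense for some maps and nondense for others.

In \cite{BET}, Bergelson, Einsiedler and Tseng used measure rigidity to show that $\ND(T)\cap D(S)$ has full dimension when $T$ is hyperbolic and $S,T$ are commuting automorphisms that generate an action without rank-one factors. They allow countably many maps $S$, but only one map $T$. Noncommuting pairs were studied by Tseng on $\T^2$ \cite{Tseng}, by Lytle and Maier under a transversality assumption on the stable subspaces \cite{LM}, and by Einsiedler and Maier for totally irreducible automorphisms in prime dimension \cite{EM}. In \cite[Remarks 1.6]{BET} it is conjectured that
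\[ \ND(T_1)\cap \ND(T_2)\cap D(S_1)\cap D(S_2) \]
is non-empty, and perhaps of full dimension, for commuting maps in general position. To our knowledge this has remained open. The second map $T_2$ is a real obstacle. With one map, one can work on a large closed $T$-invariant set and use its invariant measures. For two maps such as $\times 2$ and $\times 3$, every proper closed jointly invariant set is finite \cite{Furstenberg, Berend}.

Our starting point is an idea of Yaari \cite{Yaari}, which needs no invariant measure. To prove that almost every point of a rational line has a uniformly distributed orbit, Yaari views the frequencies in Weyl's criterion as a linear recurrence sequence, and uses the $S$-unit theorem of van der Poorten and Evertse (see \cite{Evertse}) to show that the difference of two terms rarely vanishes. We replace the line by a measure carried by points with nondense orbits. Its Fourier coefficients are large only at short sums of terms of other linear recurrences, so we have to show that the difference of two terms is rarely such a sum.

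In Section \ref{recurrence section} we prove that this can fail only because of an explicit kind of cancellation. In Section \ref{measure section} we construct the measure. It is a variant of a Riesz product whose factors vanish on intervals, with small random phases that suppress this cancellation. In Section \ref{orbit section} we combine the two and prove our main result, Theorem \ref{main theorem}: for arbitrary families $\cS$ and $\cT$ of ergodic endomorphisms, the set $\bigcap_{S\in\cS}D(S)\cap\bigcap_{T\in\cT}\ND(T)$ is empty if $S^p=T^q$ for some $S\in\cS$, $T\in\cT$ and $p,q\ge1$, and otherwise it has full dimension. Under a finiteness condition, which always holds for finite $\cS$, we can replace $D(S)$ by $\Eq(S)$. The conjecture follows (Corollary \ref{BET corollary}). Section \ref{examples section} contains applications to digit expansions and to higher-rank actions, and shows that the finiteness condition cannot be dropped.

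\section{Short sums and linear recurrences}\label{recurrence section}
Throughout, $d\ge1$, $|\cdot|$ is the Euclidean norm, $\#$ denotes cardinality, and $e(x)=\exp(2\pi i x)$.

\begin{definition}
A non-singular matrix $A\in M_d(\Z)$ is \emph{ergodic} if none of its eigenvalues is a root of unity (equivalently, it acts ergodically on $\T^d$). It is \emph{non-degenerate} if no ratio of two distinct eigenvalues is a root of unity. Two matrices, or two numbers, $A$ and $B$ have a \emph{common power} if $A^p=B^q$ for some integers $p,q\ge1$.

A complex number is \emph{expanding} if its modulus exceeds $1$. Two expanding numbers are in the same \emph{class} if they have a common power. Two ergodic matrices are \emph{linked} if some class contains an eigenvalue of each.
\end{definition}

Every sufficiently divisible power of an ergodic matrix $B$ is non-degenerate. For an eigenvalue $\lambda$ of $B$, let $\pi_{B,\lambda}$ be the spectral projection of $\C^d$ onto its generalized eigenspace. Let $L_B$ be the nilpotent matrix that equals $\log(B/\lambda)$ on each of these spaces. These matrices are polynomials in $B$ over the field generated by the eigenvalues, and
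\begin{equation}\label{jordan}
B^k=\sum_\lambda \lambda^k\exp(kL_B)\,\pi_{B,\lambda},\qquad k\in\Z,
\end{equation}
where $\exp(kL_B)$ is a polynomial in $k$ of degree less than $d$.

\begin{definition}
For ergodic $A,B$ and $p,q\ge1$, put
\[ W_{p,q}=\{\va\in\Q^d: A^{pn}\va=B^{qn}\va\text{ for all }n\ge0\},\qquad R(A,B)=\bigcup_{p,q\ge1}W_{p,q}. \]
The vectors in $R(A,B)$ are called \emph{resonant}.
\end{definition}
The set $R(A,B)$ does not change when $A$ and $B$ are replaced by positive powers. The following maps detect non-resonance one eigenvalue at a time, see Lemma \ref{linear lemma}(c).

\begin{definition}
A \emph{type} $\tau$ is either a class $\kappa$, or a pair $(A,\theta)$ where $\theta$ is an expanding eigenvalue of an ergodic matrix $A$. The \emph{class of $\tau$} is $\kappa$ in the first case and the class of $\theta$ in the second. If $B$ is ergodic and $\lambda$ is an eigenvalue of $B$ in the class of $\tau$, define a linear map $\Delta^\tau_{B,\lambda}$ on $\C^d$ by
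\begin{align*}
\Delta^{\kappa}_{B,\lambda}\vz&=\pi_{B,\lambda}\vz\in\C^d,\\
\Delta^{(A,\theta)}_{B,\lambda}\vz&=\Big((\Id-\pi_{A,\theta})\pi_{B,\lambda}\vz,\ \Big(L_A-\frac{\log|\theta|}{\log|\lambda|}L_B\Big)\pi_{B,\lambda}\vz\Big)\in\C^{2d}.
\end{align*}
\end{definition}
By \eqref{jordan}, for every $\va$ there is a vector-valued polynomial $\vu$ of degree less than $d$ such that
\begin{equation}\label{defect form}
\Delta^\tau_{B,\lambda}B^k\va=\lambda^k\vu(k).
\end{equation}

\begin{definition}
Let $\cF$ be a finite set of pairs $(B,\va)$ with $B$ ergodic and $\va\in\Z^d\setminus\{\vzero\}$. An \emph{$N$-word} over $\cF$ is a list $(c_s,B_s,\va_s,k_s)_{s=1}^r$ with $(B_s,\va_s)\in\cF$ and $c_s,k_s\in\Z$, such that
\[ 0\le r\le 6\log\log N,\qquad 0<|c_s|\le(\log N)^3,\qquad 1\le k_s\le N^2. \]
Its \emph{value} is $\sum_s c_sB_s^{k_s}\va_s$.

Given a type $\tau$, put $\vt_{s,\lambda}=\Delta^\tau_{B_s,\lambda}B_s^{k_s}\va_s$ for each $s$ and each eigenvalue $\lambda$ of $B_s$ in the class of $\tau$. The word \emph{collapses in $\tau$} if there is a non-empty set $I$ of such pairs $(s,\lambda)$, all with $k_s\ge\sqrt N$, such that $t_I=\max_{I}|\vt_{s,\lambda}|$ is positive,
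\begin{equation}\label{collapse}
\Big|\sum_{(s,\lambda)\in I}c_s\vt_{s,\lambda}\Big|\le \frac{t_I}{N},\quad\text{and}\quad |\vt_{s,\lambda}|\notin\Big(\frac{t_I}{N},\,Nt_I\Big)\ \text{ for }(s,\lambda)\notin I.
\end{equation}
\end{definition}

Here is the main result of this section.
\begin{theorem}\label{word theorem}
Let $A$ be ergodic and non-degenerate, let $\vh\in\Z^d\setminus\{\vzero\}$, and let $\cF$ be as above. There is $N_0=N_0(A,\vh,\cF)$ with the following property. Suppose that $N\ge N_0$, $\vxi_0\in\Z^d$ and $\cM\subseteq\{1,\dots,N\}$ with $\#\cM\ge N^{2/3}$. Suppose also that for each $m\in\cM$ we are given an $N$-word over $\cF$ with value $A^m\vh-\vxi_0$. Then one of these words satisfies at least one of the following:
\begin{enumerate}[font=\normalfont,label=(\roman*)]
\item $\va_s\in R(A,B_s)$ for some $s$ with $k_s\ge\sqrt N$;
\item it collapses in a type that is a class or has the form $(A,\theta)$.
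\end{enumerate}
\end{theorem}

\begin{example}
Let $A=\diag(2,9)$, $B=\diag(2,3)$, $\va=(1,1)^t$ and $\vh=(1,0)^t$. Then $\va$ is not resonant, and yet $A^m\vh=3B^m\va-B^{m+1}\va$ for all $m$. For $m\ge\sqrt N$ this word collapses in the class of $3$, because $3\cdot3^m-3^{m+1}=0$.
\end{example}

The proof requires a quantitative $S$-unit theorem that tolerates small rational factors. For a vector $\vx$ of algebraic numbers, let $\height(\vx)$ be the absolute logarithmic Weil height of $(1:x_1:\dots:x_n)$. We state the theorem with weaker constants than in the sources. What matters is that the bound is only singly exponential.

\begin{theorem}[{Schlickewei and Schmidt \cite[Proposition A]{SS}; see also \cite[Section 6]{AV}}]\label{SS theorem}
For every number field $K$ there is a constant $C_K>0$ with the following property. Let $n\ge2$, and let $\Gamma_0$ be a finitely generated subgroup of $(K^*)^n$ of rank at most $\rho$. Consider the solutions of $z_1+\dots+z_n=1$ that have the form $z_j=x_jy_j$, where
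\[ \vx\in\Gamma_0,\qquad \vy\in(\Q^*)^n,\qquad \height(\vy)\le\exp(-C_Kn^4)\height(\vx). \]
They lie in the union of at most $\exp(C_K(n+\rho)^5)$ proper linear subspaces of $K^n$.
\end{theorem}

We deduce from it a splitting lemma, and then collect some linear algebra.

\begin{lemma}\label{splitting lemma}
Let $K$ be a number field and $\Gamma\subset K^*$ a finitely generated group. There is $C=C(K,\Gamma)$ such that for all $n\ge2$, $H\ge3$ and $\vw_1,\dots,\vw_n\in K^d$, there is a set $\Omega\subset\Gamma$ with $\#\Omega\le\exp(Cn^6)(\log H)^C$ and the following property. Suppose that
\[ \sum_{j=1}^n y_jx_j\vw_j=\vzero,\qquad x_j\in\Gamma,\quad y_j\in\Z\cap[1,H], \]
and that $I\subseteq\{1,\dots,n\}$ satisfies $x_j/x_{j'}\notin\Omega$ whenever $j\in I$ and $j'\notin I$. Then $\sum_{j\in I}y_jx_j\vw_j=\vzero$.
\end{lemma}
\begin{proof}
To each solution associate the point $(z_j)=(y_jx_j)$ of the subspace $W_0\subseteq K^n$ defined by $\sum z_j\vw_j=\vzero$. A \emph{circuit} of a subspace $W\subseteq K^n$ is a non-zero linear form $\sum\gamma_jz_j$ that vanishes on $W$ and has minimal support among such forms. Up to scalars there are at most $2^n$ circuits. They span the annihilator of $W$, since the support of a non-zero form in the annihilator can be reduced by subtracting a multiple of a circuit.

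Consider a solution that lies in $W$, and a circuit of $W$ with support $j_0<\dots<j_u$. No $z_j$ vanishes, so $u\ge1$. Put
\[ x'_l=-\frac{\gamma_{j_l}x_{j_l}}{\gamma_{j_0}x_{j_0}},\qquad y'_l=\frac{y_{j_l}}{y_{j_0}},\qquad l=1,\dots,u. \]
Then $\sum x'_ly'_l=1$ and $\height(\vy')\le\log H$. Call the solution \emph{small} for this circuit if $\height(\vx')\le H_1$, where $H_1=\exp(C_Kn^4)\log H$. This is automatic if $u=1$. If $u\ge2$, apply Theorem \ref{SS theorem} to the group generated by $\Gamma^u$ and $(-\gamma_{j_l}/\gamma_{j_0})_l$. It shows that each solution which is not small is annihilated by one of at most $E=\exp(O(n^5))$ non-zero linear forms in $z_{j_1},\dots,z_{j_u}$. By minimality of the support, none of these forms vanishes on $W$.

Thus the solutions in $W$ that fail to be small for some circuit lie in at most $2^nE$ proper subspaces of $W$. Starting from $W_0$ and repeating, we obtain a family of at most $(2^nE)^{n+1}$ subspaces of $W_0$, such that every solution lies in a member $W$ of the family and is small for all circuits of $W$.

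Let $\Omega$ consist of all $x\in\Gamma$ with $\height(x\gamma_j/\gamma_{j'})\le2H_1$, where $j,j'$ belong to the support of a circuit of a member of the family. For fixed $\gamma_j/\gamma_{j'}$, the quotient of two such elements has height at most $4H_1$. The logarithmic embedding maps $\Gamma$ onto a lattice with finite kernel, so $\Gamma$ has $O(H_1^{\rank\Gamma})$ elements of height at most $4H_1$. This gives the bound on $\#\Omega$.

Finally, take a solution, its subspace $W$, and $I$ as in the statement. If $j,j'$ lie in the support of one circuit of $W$, then $x_j/x_{j'}\in\Omega$. Hence every circuit is supported in $I$ or in its complement. Each coordinate of $\sum z_j\vw_j$ is a linear combination of circuits, so its part over $I$ also vanishes on $W$.
\end{proof}

\begin{lemma}\label{linear lemma}
Let $A,B$ be ergodic and let $\va\in\Q^d\setminus\{\vzero\}$.
\begin{enumerate}[font=\normalfont,label=(\alph*)]
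\item We have $\pi_{B,\lambda}\va\ne\vzero$ for some expanding $\lambda$. Given $\Lambda>1$, every large enough $n$ satisfies $|B^{k+n}\va|\ge\Lambda|B^k\va|$ for all $k\ge0$.
\item If $A$ and $B$ are not linked, then $R(A,B)=\{\vzero\}$. If they have no common power, then $R(A,B)$ is covered by at most $d^2$ proper subspaces of $\Q^d$.
\item Suppose that $A$ is non-degenerate, $\va\notin R(A,B)$ and $p,q\ge1$. For an expanding eigenvalue $\lambda$ of $B$, let $\tau(\lambda)=(A,\theta)$ if $A$ has an eigenvalue $\theta$ with $\theta^p=\lambda^q$, and otherwise let $\tau(\lambda)$ be the class of $\lambda$. Then for some such $\lambda$ the sequence $(\Delta^{\tau(\lambda)}_{B,\lambda}B^k\va)_{k\ge0}$ is not identically zero.
\end{enumerate}
\end{lemma}
\begin{proof}
We first claim that if $G\in M_d(\Q)$ satisfies $G\pi_{B,\lambda}B^k\va=\vzero$ for all $k\ge0$ and all expanding $\lambda$, then $GB^k\va=\vzero$ for all $k\ge0$. The polynomials $P$ with $GP(B)B^k\va=\vzero$ for all $k\ge0$ form an ideal of $\C[z]$, which is defined by rational linear conditions. Its monic generator is therefore rational. It divides the characteristic polynomial of $B$, and by assumption it also divides $\prod_{|\lambda|\le1}(z-\lambda)^d$. By Kronecker's theorem its roots are roots of unity. Since $B$ is ergodic, the generator is $1$, as claimed.

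(a) The first statement is the claim with $G=\Id$. By \eqref{jordan} it implies $|B^k\va|\asymp(k+1)^l\rho^k$ for some $l\ge0$ and $\rho>1$, which gives the second.

(b) The subspace $W_{p,q}$ is $A^p$-invariant, and $A^p=B^q$ on it. It is proper unless $A^p=B^q$. If it is non-zero, then by (a) the restriction of $A^p$ to it has an expanding eigenvalue. Thus $\theta^p=\lambda^q$ for expanding eigenvalues $\theta$ of $A$ and $\lambda$ of $B$. In particular $A$ and $B$ are linked, and $q/p=\log|\theta|/\log|\lambda|$ takes at most $d^2$ values. Since $W_{p,q}\subseteq W_{np,nq}$ for all $n\ge1$, the subspaces with a given ratio are all contained in one of them.

(c) Suppose that all these sequences vanish, and let $V_\lambda$ be the complex span of the vectors $\pi_{B,\lambda}B^k\va$. If $\tau(\lambda)$ is a class, then $V_\lambda=\{\vzero\}$. If $\tau(\lambda)=(A,\theta)$, then $V_\lambda$ lies in the image of $\pi_{A,\theta}$ and $pL_A=qL_B$ on $V_\lambda$. As $V_\lambda$ is $L_B$-invariant, \eqref{jordan} gives $A^p=B^q$ on $V_\lambda$. The claim with $G=A^p-B^q$ now shows that $A^pB^k\va=B^{k+q}\va$ for all $k\ge0$. Hence $\va\in W_{p,q}$, a contradiction.
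\end{proof}

\begin{proof}[Proof of Theorem \ref{word theorem}]
Implied constants depend only on $A$, $\vh$ and $\cF$, and $N$ is large in terms of these. Put $\ell=\log\log N$. Let $K$ and $\Gamma$ be the field and the multiplicative group generated by the eigenvalues of $A$ and of the matrices in $\cF$.

\emph{Step 1: splitting into blocks.}
There are $\exp(O(\ell^2))$ choices for $r$ and $(c_s,B_s,\va_s)_{s\le r}$. After reducing $\cM$ by this factor, we may assume that only the exponents $k_s=k_s(m)$ depend on $m$. Set $(c_0,B_0,\va_0,k_0)=(-1,A,\vh,m)$. For $0\le s\le r$ and each eigenvalue $\lambda$ of $B_s$, put
\[ x_{s,\lambda}=\lambda^{k_s},\qquad \vz_{s,\lambda}=c_s\pi_{B_s,\lambda}B_s^{k_s}\va_s. \]
Add one more index $*$, with $x_*=1$ and $\vz_*=\vxi_0$. The vectors $\vz$ add up to zero. By \eqref{jordan}, $\vz_{s,\lambda}=\sum_{l=0}^{d-1}k_s^l\,x_{s,\lambda}\vw_{s,\lambda,l}$, where $\vw_{s,\lambda,l}\in K^d$ does not depend on $m$. So Lemma \ref{splitting lemma} applies with $n=O(\ell)$ and $H=N^{2d}$, and gives a set $\Omega$.

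Add to $\Omega$ the number $1$ and all quotients $\lambda^k/\lambda'^{k'}$ with modulus in $[N^{-2d-2},N^{2d+2}]$, where $\lambda,\lambda'$ are expanding eigenvalues of matrices in $\cF$ that lie in the same class. There are $O(\log N)$ such quotients, because a fixed power of each has the form $\lambda^{n}$ with $n=O(\log N)$. Then close $\Omega$ under inversion. We have $\#\Omega\le\exp(O(\ell^6))$.

For each $m$, join two indices if the ratio of their $x$'s lies in $\Omega$, and label the edge by this ratio. There are $\exp(O(\ell^8))$ possible labelled graphs. Hence the labelled graph is the same for all $m$ in a set $\cM'\subseteq\cM$ with $\#\cM'\ge\sqrt N$. Call its connected components \emph{blocks}. For $m\in\cM'$ the vectors $\vz$ in each block add up to zero, and the ratio of two $x$'s in one block does not depend on $m$.

\emph{Step 2: the exponents are linear in $m$.}
Let $m_0=\max\cM'$, let $p\ge1$ be the greatest common divisor of the numbers $m-m_0$ for $m\in\cM'$, and write $\cM'=m_0+p\cM''$. Let $J\subseteq\{0,\dots,r\}$ be the smallest set that contains $0$ and contains $s'$ whenever some $(s',\lambda')$ shares a block with some $(s,\lambda)$, $s\in J$. We claim that for each $s\in J$ there is an integer $q_s\ne0$ with
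\[ k_s(m_0+pn)=k_s(m_0)+q_sn,\qquad n\in\cM''. \]
This holds for $s=0$, with $q_0=p$. Suppose it holds for $s$, and that $(s',\lambda')$ shares a block with $(s,\lambda)$. Then
\[ \lambda'^{\,k_{s'}(m_0+pn)-k_{s'}(m_0)}=\lambda^{q_sn},\qquad n\in\cM''. \]
Since $\cM''$ generates $\Z$, we have $\lambda^{q_s}=\lambda'^{q_{s'}}$ for an integer $q_{s'}$. Neither $\lambda$ nor $\lambda'$ is a root of unity, so the claim holds for $s'$. For the same reason, $*$ is not in this block.

Thus a block that contains a pair with $s\in J$ has a \emph{rate} $\Theta$, equal to $\lambda^{q_s}$ for all its pairs $(s,\lambda)$. From now on $k_s$ and $\vz_{s,\lambda}$ denote the values at $m=m_0$. At $m=m_0+pn$, the sum over such a block is $\Theta^n\sum\exp(q_snL_{B_s})\vz_{s,\lambda}$. The last sum is a polynomial in $n$ of degree less than $d$ that vanishes on $\cM''$, so it is zero. Its first two coefficients give
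\begin{equation}\label{block identities}
\sum\vz_{s,\lambda}=\vzero,\qquad \sum q_sL_{B_s}\vz_{s,\lambda}=\vzero,
\end{equation}
where the sums are over the block. If $q_s>0$, then $k_s\ge\#\cM'\ge\sqrt N$. If the rate is expanding, then each pair of the block has either $q_s>0$ and $|\lambda|>1$, or $q_s<0$ and $|\lambda|<1$. In the second case,
\begin{equation}\label{small terms}
|\vz_{s,\lambda}|=O((\log N)^3).
\end{equation}

\emph{Step 3: the word of $m_0$ satisfies \textup{(i)} or \textup{(ii)}.}
By Lemma \ref{linear lemma}(a), $\pi_{A,\theta_0}\vh\ne\vzero$ for some expanding $\theta_0$, and then $|\vz_{0,\theta_0}|\gg|\theta_0|^{\sqrt N}$. The block of $(0,\theta_0)$ has rate $\theta_0^p$. It contains no other pair with $s=0$, because $A$ is non-degenerate. By \eqref{block identities} and \eqref{small terms}, there is therefore $s_1\in J\setminus\{0\}$ with $q_{s_1}>0$.

Assume that (i) fails, so that $\va_{s_1}\notin R(A,B_{s_1})$. Lemma \ref{linear lemma}(c), with $q=q_{s_1}$, provides an eigenvalue $\lambda_1$ of $B_{s_1}$ and a type $\tau=\tau(\lambda_1)$. Only finitely many polynomials $\vu$ can arise in \eqref{defect form} from $A$ and $\cF$. For large $N$, each non-zero one has no zeros $k\ge\sqrt N$ and satisfies
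\begin{equation}\label{polynomial size}
|\vu(k)|\in\{0\}\cup[N^{-1},N^{2d}]\quad\text{for all integers }1\le k\le N^2.
\end{equation}
Consider the block of $(s_1,\lambda_1)$, and let $I$ be the set of its pairs with $s\ge1$ and $|\lambda|>1$. For these pairs, $\lambda$ is in the class of $\tau$ and $k_s\ge\sqrt N$. Moreover, $t_I\ge|\lambda_1|^{\sqrt N}/N\ge N^2$.

If $\tau$ is a class, then the rate is not an eigenvalue of $A^p$, so the block has no pair with $s=0$. The first identity in \eqref{block identities}, together with \eqref{small terms}, gives $|\sum_Ic_s\vt_{s,\lambda}|\le N$. If $\tau=(A,\theta)$, then the rate is $\theta^p$, so $q_s/p=\log|\theta|/\log|\lambda|=O(1)$ throughout the block. By \eqref{block identities},
\[ \sum(\Id-\pi_{A,\theta})\vz_{s,\lambda}=\vzero,\qquad \sum\Big(L_A-\frac{q_s}{p}L_{B_s}\Big)\vz_{s,\lambda}=\vzero. \]
The only possible pair with $s=0$ is $(0,\theta)$, and it contributes zero to both sums. So again $|\sum_Ic_s\vt_{s,\lambda}|\le N$. This proves the first condition in \eqref{collapse}.

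For the second, let $(s,\lambda)\in I$ attain $t_I$, and suppose that $t_I/N<|\vt_{s',\lambda'}|<Nt_I$. By \eqref{defect form} and \eqref{polynomial size}, the modulus of $x_{s,\lambda}/x_{s',\lambda'}$ lies in $[N^{-2d-2},N^{2d+2}]$. This ratio is then in $\Omega$, so $(s',\lambda')$ belongs to the block, and hence to $I$.
\end{proof}

\begin{remark}
(a) For empty words, Theorem \ref{word theorem} only says that $A^m\vh$ rarely repeats a value. This is the kind of statement used in \cite{Yaari}.

(b) The use of Diophantine approximation to show that an integer cannot have few digits in two independent bases goes back to Senge and Straus \cite{SengeStraus}. The qualitative theory of polynomial-exponential equations, including the splitting into vanishing subsums, is due to Laurent \cite{Laurent}. Here the bounds have to be uniform in $\vxi_0$ and allow about $\log\log N$ unknowns.
\end{remark}

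\section{The smoothed Riesz product}\label{measure section}
A Riesz product $\prod_l(1+\cos2\pi\langle\vb_l,\vx\rangle)$ has large Fourier coefficients only at short sums of the $\vb_l$. To make an orbit nondense, we need factors that vanish on an interval. Such factors have infinite spectrum, so a frequency has many representations, and some of them may collapse. We deal with the first difficulty by smoothing before each multiplication, and with the second by random phases.

We write $\|x\|$ for the distance from $x\in\R$ to $\Z$, and $\widehat\mu(\vxi)=\int e(-\langle\vxi,\vx\rangle)\,d\mu(\vx)$. In this section $\C^n$ is regarded as a real Euclidean space.

\begin{definition}
A family of non-zero vectors in a Euclidean space is \emph{$Q$-separated} if the norms of any two members with distinct indices differ by a factor of at least $Q$.

Let $\cB$ be a countable set. A \emph{test} $\sigma$ on $\cB$, with \emph{gap} $Q_\sigma\ge2$, is a $Q_\sigma$-separated family $(\vt_\iota)_{\iota\in I_\sigma}$ of \emph{entries}, each of which is attached to an element $\beta(\iota)\in\cB$. A finitely supported family of integers $(c_\beta)_{\beta\in\cB}$ \emph{passes $\sigma$ at level $\varepsilon$} if
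\begin{equation}\label{pass}
\Big|\sum_{\iota'\in I_\sigma,\ |\vt_{\iota'}|\le|\vt_\iota|}c_{\beta(\iota')}\vt_{\iota'}\Big|\ge\frac{\varepsilon}{2}|\vt_\iota|\quad\text{for every $\iota\in I_\sigma$ with }c_{\beta(\iota)}\ne0.
\end{equation}
\end{definition}

\begin{proposition}\label{measure proposition}
Let $Q\ge32$, and let $(\vb_\beta)_{\beta\in\cB}$ be an infinite $Q$-separated family in $\Z^d$ with $|\vb_\beta|\ge Q$. Suppose we are given countably many tests on $\cB$ such that
\begin{equation}\label{load}
\sum_\sigma\frac{\#\{\iota\in I_\sigma:\beta(\iota)=\beta\}}{Q_\sigma}\le\frac1{16}\quad\text{for every }\beta\in\cB.
\end{equation}
Then there is a Borel probability measure $\mu$ on $\T^d$ with the following properties.
\begin{enumerate}[font=\normalfont,label=(\alph*)]
\item For $\mu$-a.e.\ $\vx$, we have $\|\langle\vb_\beta,\vx\rangle\|\ge1/8$ for all $\beta$.
\item Every ball of radius $3/Q$ has positive measure, and every Borel set of positive measure has Hausdorff dimension at least $d-\log2/\log Q$.
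\item If $\vxi\in\Z^d$ and $|\widehat\mu(\vxi)|>\varepsilon>0$, then $\vxi=\sum c_\beta\vb_\beta$ for some integers $c_\beta$, where $|c_\beta|\le1/\varepsilon$, at most $3\log(1/\varepsilon)$ of them are non-zero, and $(c_\beta)$ passes all the tests at level $\varepsilon$.
\end{enumerate}
\end{proposition}
\begin{proof}
Identify $\cB$ with $\{1,2,\dots\}$ so that the norms increase. Then $|\vb_l|\ge Q^l$. Put $\vv_l=\vb_l/|\vb_l|^2$. Let $f(x)=2$ if $\|x\|\ge1/4$ and $f(x)=0$ otherwise, so that $\widehat f(0)=1$ and $|\widehat f(c)|\le2/(\pi|c|)$ for $c\ne0$. Let $\phi(u)=\max\{0,1-|u|\}$ and $\sinc x=\sin(\pi x)/(\pi x)$. We will use the classical identities
\begin{equation}\label{sinc}
\widehat\phi=\sinc^2,\qquad\sum_{c\in\Z}\phi(x-c)=\sum_{c\in\Z}\sinc^2(x-c)=1.
\end{equation}

Take independent random variables $U_\iota$, uniform on $[-1/2,1/2]$, one for each entry of each test. Define the phases
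\[ \eta_l=\sum_\sigma\ \sum_{\iota'\in I_\sigma,\ \beta(\iota')=l}\ \ \sum_{\iota\in I_\sigma,\ |\vt_\iota|>|\vt_{\iota'}|}U_\iota\frac{\langle\vt_{\iota'},\vt_\iota\rangle}{|\vt_\iota|^2}. \]
The absolute values of the terms in the innermost sum add up to at most $\frac12\sum_{n\ge1}Q_\sigma^{-n}\le1/Q_\sigma$. Hence $|\eta_l|\le1/16$ by \eqref{load}.

Given the phases, define a Markov chain on $\T^d$. The point $X_0$ is Haar distributed, and $X_l=X_{l-1}+u_l\vv_l$, where $u_l\in[-1,1]$ has conditional density
\[ u\mapsto\phi(u)f(\langle\vb_l,X_{l-1}\rangle+u+\eta_l). \]
This is a probability density by \eqref{sinc}. The points $X_l$ converge to a point $X$, whose distance from $X_l$ is at most $2/|\vb_{l+1}|$. Let $\mu$ be the law of $X$, averaged over the phases. Given the phases, $X_l$ has a density $g_l$, where $g_0=1$ and
\begin{equation}\label{density}
g_l(\vx)=f(\langle\vb_l,\vx\rangle+\eta_l)\int\phi(u)\,g_{l-1}(\vx-u\vv_l)\,du.
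\end{equation}

(a) Almost surely $\|\langle\vb_l,X_l\rangle+\eta_l\|\ge1/4$. Therefore $\|\langle\vb_l,X\rangle\|\ge\frac14-\frac1{16}-\frac2Q\ge\frac18$.

(b) The first statement holds because $X$ is within $2/Q$ of $X_0$. By \eqref{density}, $g_l\le2^l$. If $X$ lies in a ball of radius $Q^{-l}$, then $X_l$ lies in the concentric ball of twice the radius. So the first ball has measure at most $2^l(4Q^{-l})^d$, and the mass distribution principle gives the second statement.

(c) By \eqref{density} and Parseval's identity,
\[ \widehat g_l(\vxi)=\sum_{c\in\Z}\sinc^2(\langle\vxi,\vv_l\rangle-c)\,\widehat f(c)\,e(c\eta_l)\,\widehat g_{l-1}(\vxi-c\vb_l). \]
The factors $\sinc^2$ are non-negative, add up to $1$, and do not depend on the phases. Iterating and taking expectations, we see that $\mathbb{E}\,\widehat g_n(\vxi)$ is a convex combination of $0$ and the numbers
\[ \mathbb{E}\,e\Big(\sum_{l\le n}c_l\eta_l\Big)\cdot\prod_{l\le n}\widehat f(c_l),\qquad\text{where } (c_l)\in\Z^n\text{ and }\sum_{l\le n}c_l\vb_l=\vxi. \]
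As $\mathbb{E}\,\widehat g_n(\vxi)\to\widehat\mu(\vxi)$, one of these numbers has modulus greater than $\varepsilon$. Put $c_l=0$ for $l>n$. The bound on $\widehat f$ gives $|c_l|\le1/\varepsilon$, and shows that at most $\log(1/\varepsilon)/\log(\pi/2)\le3\log(1/\varepsilon)$ of the $c_l$ are non-zero.

Now let $\iota$ be an entry with $c=c_{\beta(\iota)}\ne0$, and let $\vw$ be the sum in \eqref{pass}. The coefficient of $U_\iota$ in $\sum c_l\eta_l$ is $x-c$, where $x=\langle\vw,\vt_\iota\rangle/|\vt_\iota|^2$. We have $|\sinc(x-c)|\le2|x|$: this is trivial for $|x|\ge1/2$, and otherwise $|x-c|\ge1/2$. By independence,
\[ \varepsilon<\Big|\mathbb{E}\,e\Big(\sum c_l\eta_l\Big)\Big|\le|\sinc(x-c)|\le\frac{2|\vw|}{|\vt_\iota|}.\qedhere \]
\end{proof}

\section{Applications to toral endomorphisms}\label{orbit section}
Recall that $D(S)$, $\ND(S)$ and $\Eq(S)$ are defined by forward orbits. A set is \emph{thick} if its intersection with every non-empty open subset of $\T^d$ has Hausdorff dimension $d$. The next lemma is known; its last assertion is due to Schmidt \cite{Schmidt64}.

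\begin{lemma}\label{power lemma}
Let $S$ be ergodic and $p\ge1$. The closure of a nondense orbit of $S$ is a null set. Moreover, $D(S^p)=D(S)$ and $\Eq(S^p)=\Eq(S)$.
\end{lemma}
\begin{proof}
The closure $Y$ of an $S^p$-orbit satisfies $Y\subseteq S^{-p}Y$. By ergodicity it is null or equal to $\T^d$. If it is null, then so is $\bigcup_{0\le l<p}S^lY$, which is the closure of the $S$-orbit. This proves the first two assertions.

Since $S$ preserves Haar measure, $\Eq(S^p)\subseteq\Eq(S)$. Conversely, let $\vx\in\Eq(S)$, $\vh\in\Z^d\setminus\{\vzero\}$ and $\zeta^p=1$. We have $(S^t)^l\vh\ne\vh$ for $l\ge1$, so van der Corput's inequality shows that the averages of $\zeta^ne(\langle\vh,S^n\vx\rangle)$ tend to $0$. Summing over $\zeta$ gives Weyl's criterion for $(S^{pn}\vx)$.
\end{proof}

We come to the main result of the paper.
\begin{theorem}\label{main theorem}
Let $\cS$ and $\cT$ be non-empty, possibly infinite, sets of ergodic matrices in $M_d(\Z)$, and let
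\[ Z=\bigcap_{S\in\cS}D(S)\cap\bigcap_{T\in\cT}\ND(T). \]
\begin{enumerate}[font=\normalfont,label=(\alph*)]
\item The set $Z$ is non-empty if and only if no member of $\cS$ has a common power with a member of $\cT$. In that case $Z$ is thick.
\item Suppose that this condition holds. Let $\cS_0\subseteq\cS$ be such that each $T\in\cT$ is linked to only finitely many members of $\cS_0$. Then $Z\cap\bigcap_{S\in\cS_0}\Eq(S)$ is thick.
\end{enumerate}
\end{theorem}
\begin{proof}
The condition in (a) is necessary by Lemma \ref{power lemma}. The rest of (a) is the case $\cS_0=\emptyset$ of (b), so we prove (b). By the same lemma we may assume that all members of $\cS$ are non-degenerate. Fix $Q\ge16(d+1)$.

\emph{Step 1: vectors and powers.}
List $\cT$ as $T_1,T_2,\dots$, with repetitions allowed. List $\cS$ as $S_1,S_2,\dots$, with each member repeated infinitely often. The construction runs in stages, and stage $j$ takes care of the matrices in
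\[ \cA_j=\{S_j^t\}\cup\{S_{j'}^t: j'\le j,\ S_{j'}\in\cS_0\}. \]
For each $i$ there is $\ell_i\ge1$ such that $T_i$ is linked to at most $\ell_i$ members of any $\cA_j$. Let
\[ F_i=\{(1,u,\dots,u^{d-1})^t: u=1,\dots,d^3\ell_i\}. \]
A proper subspace contains this vector for at most $d-1$ values of $u$. By Lemma \ref{linear lemma}(b), we can therefore choose $\va_{i,j}\in F_i$ such that
\begin{equation}\label{nonresonant}
\va_{i,j}\notin R(A,T_i^t)\quad\text{for all }A\in\cA_j.
\end{equation}

We only consider classes that contain an eigenvalue of some $T_i$, and types of these classes. A type is \emph{active at stage $j$} if it is a class, or has the form $(A,\theta)$ with $A\in\cA_j$. Let $\nu_\kappa$ be the largest number of types of class $\kappa$ that are active at one stage. If $\kappa$ contains an eigenvalue of $T_i$, then $1\le\nu_\kappa\le1+d\ell_i$. Put $Q_\kappa=Q\nu_\kappa$. Let $\omega_i$ be the maximum of $\nu_\kappa\lceil2\log_2Q_\kappa+1\rceil$ over the classes $\kappa$ that contain an eigenvalue of $T_i$, and define $C_i$, $E_i$ and $\Lambda_i$ by
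\[ C_i=d(d+1)\,\omega_i\,\#F_i,\qquad E_i=2(C_1+\dots+C_i),\qquad \log_2\Lambda_i=2^{i+3}C_i. \]
By Lemma \ref{linear lemma}(a), there is a non-degenerate power $B_i$ of $T_i^t$ whose expanding eigenvalues have modulus at least $2\Lambda_i$, and such that
\begin{equation}\label{growth}
|B_i^{k+1}\va|\ge\Lambda_i|B_i^k\va|,\qquad k\ge0,\ \va\in F_i.
\end{equation}
Let $\cF_j=\{(B_i,\va):i\le j,\ \va\in F_i\}$.

\emph{Step 2: the stages.}
Put $n_0=2$, and choose integers $n_j>n_{j-1}^4$ so large that the following conditions hold.
\begin{enumerate}[label=(N\arabic*)]
\item We have $\log\sqrt{n_j}\ge2^{E_j}$. Also $\sqrt{n_j}\ge N_0(S_{j'}^t,\vh,\cF_j)$ whenever $j'\le j$ and $0<|\vh|\le j$, with $N_0$ as in Theorem \ref{word theorem}.
\item Let $\tau$ be active at stage $j$, let $\kappa$ be its class, and let $i\le j$ and $\va\in F_i$. Consider those sequences $\delta_\lambda(k)=|\Delta^\tau_{B_i,\lambda}B_i^k\va|$ that are not identically zero. For all $k\ge n_j$ they satisfy $\delta_\lambda(k+1)\ge\Lambda_i\delta_\lambda(k)>0$, and for $\lambda\ne\lambda'$ the numbers $\delta_\lambda(k)$ and $\delta_{\lambda'}(k)$ differ by a factor of at least $Q_\kappa$.
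\end{enumerate}
Condition (N2) concerns finitely many sequences. It holds for large $n_j$ by \eqref{defect form}, because $|\lambda|\ge2\Lambda_i$, and because distinct eigenvalues of a non-degenerate matrix that lie in one class have distinct moduli. For $k\ge n_1$, let $j(k)$ be the index $j$ with $n_j\le k<n_{j+1}$.

\emph{Step 3: frequencies and tests.}
Let $\cB=\{(i,k):i\ge1,\ k\ge n_i\}$ and
\[ \vb_{i,k}=M_{i,k}B_i^k\va_{i,j(k)},\qquad M_{i,k}\in\{1,2,4,\dots,2^{E_i}\}, \]
where the multipliers $M_{i,k}$ are still to be chosen. By \eqref{growth}, $|\vb_{i,k}|\ge\Lambda_i^k\ge Q^k$. The \emph{basic test} has the entries $\vb_{i,k}$ and gap $Q$. For each type $\tau$, of class $\kappa$, there is one more test, with gap $Q_\kappa$. Its entries are the non-zero vectors $\Delta^\tau_{B_i,\lambda}\vb_{i,k}$, indexed by the triples $(i,k,\lambda)$ for which $(i,k)\in\cB$, the type $\tau$ is active at stage $j(k)$, and $\lambda\in\kappa$ is an eigenvalue of $B_i$. Each entry is attached to its pair $(i,k)$. A triple occurs in at most $\nu_\kappa$ tests, so the sum in \eqref{load} is at most $(d+1)/Q\le1/16$.

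We now choose the multipliers so that all these families are separated as required. We proceed in the lexicographic order of $(i,k)$, which is a well-ordering. Two entries of one test that are attached to the same pair are separated by (N2). So call a value of $M_{i,k}$ \emph{bad} if it makes the norm of an entry attached to $(i,k)$ differ by a factor less than $Q_\sigma$ from the norm of an earlier entry of the same test $\sigma$.

One new entry and one earlier entry account for at most $2\log_2Q_\sigma+1$ bad values. They do so only if, without the multipliers, the binary logarithms of their norms differ by at most $E_i+\log_2Q_\sigma\le2E_i$. In a given test, sort the entries with first index $i'\le i$ according to the vector $\va\in F_{i'}$ and the eigenvalue. This gives at most $d\,\#F_{i'}$ subfamilies. Without the multipliers, each of them is $\Lambda_{i'}$-separated, by \eqref{growth} and (N2). Hence each contains at most $1+4E_i/\log_2\Lambda_{i'}$ entries that matter for a given new entry.

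The new entries form at most $d+1$ groups: the basic entry, and at most $\nu_\kappa$ entries for each expanding eigenvalue of $B_i$, where $\kappa$ is its class. A test of class $\kappa$ has entries with first index $i'$ only if $\kappa$ contains an eigenvalue of $T_{i'}$, and then $\nu_\kappa(2\log_2Q_\kappa+1)\le\omega_{i'}$. For the basic test, $2\log_2Q+1\le\omega_{i'}$. So the number of bad values is at most
\[ \sum_{i'\le i}C_{i'}\Big(1+\frac{4E_i}{\log_2\Lambda_{i'}}\Big)=\frac{E_i}{2}+E_i\sum_{i'\le i}2^{-i'-1}<E_i, \]
and we can choose a value that is not bad. Let $\mu$ be the measure given by Proposition \ref{measure proposition}.

\emph{Step 4: Weyl sums.}
Fix $S\in\cS$ and $\vh\in\Z^d\setminus\{\vzero\}$, and put $A=S^t$. Call an integer $N\ge n_1^2$ \emph{good} if $A\in\cA_{j(k)}$ for all $\sqrt N\le k\le N^2$. We claim that for all sufficiently large good $N$,
\begin{equation}\label{variance}
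\int\Big|\frac1N\sum_{m=1}^Ne(\langle\vh,S^m\vx\rangle)\Big|^2d\mu(\vx)\le\frac1{(\log N)^2}+\frac1{N^{1/3}}.
\end{equation}
Put $\varepsilon=(\log N)^{-2}$. The integral equals $N^{-2}\sum_{m,n\le N}\widehat\mu(A^m\vh-A^n\vh)$. If \eqref{variance} fails, then for some $n\le N$ the set $\cM$ of $m\le N$ with $|\widehat\mu(A^m\vh-A^n\vh)|>\varepsilon$ has at least $N^{2/3}$ elements. For each $m\in\cM$, take a representation
\[ A^m\vh-A^n\vh=\sum c_{i,k}\vb_{i,k} \]
as in Proposition \ref{measure proposition}(c). Apply the basic test at the largest frequency that occurs. It shows that all frequencies that occur satisfy $Q^k\le|\vb_{i,k}|\le2\varepsilon^{-1}|A^m\vh-A^n\vh|\le\exp(O(N))$. So $k\le N^2$ when $N$ is large.

Let $j=j(N^2)$. All pairs $(i,k)$ that occur have $i\le j$, and $N\ge\sqrt{n_j}$. By (N1), their multipliers are at most $\log N$. Each representation is therefore an $N$-word over $\cF_j$, with coefficients $c_{i,k}M_{i,k}$. Since $j\to\infty$ as $N\to\infty$, (N1) also gives $N\ge N_0(A,\vh,\cF_j)$ for large $N$. Apply Theorem \ref{word theorem} with $\vxi_0=A^n\vh$. Alternative (i) is excluded by \eqref{nonresonant}, because $N$ is good. Hence one of the words collapses in a type $\tau$, which is active at stage $j(k)$ for all $\sqrt N\le k\le N^2$.

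Let $I$ be as in \eqref{collapse}. Each non-zero $\vt_{s,\lambda}$ with $(s,\lambda)\in I$, times its multiplier, is an entry of the test of $\tau$. Let $\vt_\iota$ be the largest of these entries, so that $t_I\le|\vt_\iota|\le t_I\log N$. By \eqref{collapse}, the sum in \eqref{pass} consists of $\sum_Ic_s\vt_{s,\lambda}$ and at most $6d\log\log N$ further terms $c_s\vt_{s,\lambda}$, each with $|\vt_{s,\lambda}|\le t_I/N$. For large $N$ its norm is at most
\[ \big(1+6d(\log\log N)(\log N)^3\big)\frac{t_I}{N}<\frac\varepsilon2|\vt_\iota|. \]
So the representation does not pass the test of $\tau$. This contradiction proves \eqref{variance}.

\emph{Step 5: conclusion.}
Let $S\in\cS$. The number $N=n_j^2$ is good whenever $S_j=S$, and the right side of \eqref{variance} is summable along these $N$. Hence, for $\mu$-a.e.\ $\vx$, the empirical measures of the $S$-orbit converge to Haar measure along this sequence. In particular, $\vx\in D(S)$.

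If $S\in\cS_0$, then all large $N$ are good. The right side of \eqref{variance} is summable along $N_l=\lceil\exp(l^{2/3})\rceil$, and $N_{l+1}/N_l\to1$. So the Weyl averages tend to zero $\mu$-almost everywhere, and $\vx\in\Eq(S)$ for $\mu$-a.e.\ $\vx$.

By Proposition \ref{measure proposition}(a), for $\mu$-a.e.\ $\vx$ and all $k\ge n_i$,
\[ \big\|\langle M_{i,k}\va_{i,j(k)},(B_i^t)^k\vx\rangle\big\|\ge\tfrac18. \]
For fixed $i$, the vectors $M_{i,k}\va_{i,j(k)}$ lie in a finite set. The points $(B_i^t)^k\vx$, $k\ge n_i$, therefore avoid a neighbourhood of $\vzero$. By Lemma \ref{power lemma}, $\vx\in\ND(T_i)$.

We have shown that the set in (b) has full $\mu$-measure. By Proposition \ref{measure proposition}(b), its intersection with any ball of radius $3/Q$ has dimension at least $d-\log2/\log Q$. The set does not depend on $Q$, so we may let $Q\to\infty$.
\end{proof}

In \cite{BET}, orbits of automorphisms are two-sided. The next corollary covers both conventions, and the conjecture stated there is the case of two commuting pairs of maps.

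\begin{corollary}\label{BET corollary}
Let $S_1,\dots,S_n$ be ergodic, and let $\cT$ be any set of ergodic matrices, none of which has a common power with any $S_j$. Then
\[ \Eq(S_1)\cap\dots\cap\Eq(S_n)\cap\bigcap_{T\in\cT}\ND(T) \]
is thick. If $\cT\subseteq GL_d(\Z)$ and $S_j^p\ne T^q$ for all $j$, all $T\in\cT$, $p\ge1$ and $q\in\Z$, then the set remains thick when the two-sided $T$-orbits are required to be nondense.
\end{corollary}
\begin{proof}
The first statement is Theorem \ref{main theorem}(b) with $\cS_0=\cS$ finite. For the second, add the inverses to $\cT$. By Lemma \ref{power lemma}, the closure of the two-sided orbit is then a union of two null sets.
\end{proof}

\begin{remark}
(a) For a single map $T$, one can try to obtain points of $\ND(T)\cap D(S)$ from results on typical points of $T$-invariant measures, such as those of Host \cite{Host} and Hochman \cite{Hochman}. Our measure is built for the purpose, and we prove nothing about general invariant measures. We also do not treat the analogous question for the homogeneous spaces considered in \cite{BET}.

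(b) If $\ND(T)$ is replaced by the larger set $\T^d\setminus\Eq(T)$, one arrives at the older problem of normality to different bases or matrices. It was studied for $d=1$ by Cassels \cite{Cassels}, Schmidt \cite{Schmidt60, Schmidt62} and Pollington \cite{Pollington}, for commuting matrices by Schmidt \cite{Schmidt64} and Brown and Moran \cite{BM}, and for $d=2$ by Brown, Moran and Pollington \cite{BMPo} (see also \cite{ET}). Uniform distribution can be spoiled for one map at a time, on disjoint time intervals. Nondensity restricts the orbits of all the maps at all times, and this is what Section \ref{measure section} and Step 3 are designed for.

(c) The method of proving normality almost everywhere for a Riesz product by counting short sums is due to Brown, Moran and Pearce \cite{BMPe}. The passage from \eqref{variance} to almost sure convergence is the argument of Davenport, Erd\H{o}s and LeVeque \cite{DEL}.
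\end{remark}

\section{Examples}\label{examples section}
In the first three examples, infinitely many orbits can be required to be nondense at once. The last one shows that parts (a) and (b) of Theorem \ref{main theorem} cannot be merged.

\begin{example}
Let $d=1$, and split the integers $b\ge2$ into two non-empty sets $\mathcal{R}$ and $\cT$, so that integers with a common power are in the same set. Let $\cS=\cS_0$ contain one integer from each class that meets $\mathcal{R}$. No member of $\cT$ is linked to a member of $\cS$. By Theorem \ref{main theorem} and Lemma \ref{power lemma}, there is a thick set of numbers that are normal to every base in $\mathcal{R}$ and omit some block of digits in every base in $\cT$. Schmidt \cite{Schmidt62} proved existence, and Pollington \cite{Pollington} full dimension, under the weaker requirement that the number is not normal to the bases in $\cT$.
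\end{example}

\begin{example}
Let $\alpha:\Z^r\to GL_d(\Z)$ be a homomorphism such that $\alpha(\mathbf{n})$ is ergodic for all $\mathbf{n}\ne\vzero$. Split the primitive vectors of $\Z^r$ arbitrarily into two non-empty sets $P_1$ and $P_2$. Then
\[ \bigcap_{\mathbf{n}\in P_1}\Eq(\alpha(\mathbf{n}))\cap\bigcap_{\mathbf{n}\in P_2}\ND(\alpha(\mathbf{n})) \]
is thick. Indeed, after simultaneous triangularization the eigenvalues of $\alpha(\mathbf{n})$ are $\chi_1(\mathbf{n}),\dots,\chi_d(\mathbf{n})$, where each $\chi_l:\Z^r\to\C^*$ is an injective homomorphism. If $\chi_l(\mathbf{n})$ and $\chi_l(\mathbf{n}')$ have a common power, then $p\mathbf{n}=q\mathbf{n}'$ with $p,q\ge1$, and for primitive vectors this forces $\mathbf{n}=\mathbf{n}'$. So distinct primitive vectors give matrices without a common power, and each of these matrices is linked to at most $d^2$ of them. Theorem \ref{main theorem}(b) applies.
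\end{example}

\begin{example}
Let $S$ be any ergodic matrix, and let $\cT$ consist of all ergodic matrices that have no common power with $S$. By Corollary \ref{BET corollary}, a thick set of points is uniformly distributed under $S$ and has a nondense orbit under every member of $\cT$. Here $\cT$ may contain conjugates of $S$, as well as maps that share a factor with $S$. For instance, if $S=\diag(2,9)$, then $\diag(2,3)\in\cT$. We obtain points $(x,y)$ for which $x$ is normal to base $2$ and $y$ is normal to base $3$, while $(2^nx,3^ny)$ is not dense in $\T^2$.
\end{example}

\begin{example}
Let $T=2\,\Id$ on $\T^2$, and let $\cS$ be the set of $GL_2(\Z)$-conjugates of $\diag(2,3)$. No power of a member of $\cS$ is scalar, so $\ND(T)\cap\bigcap_{S\in\cS}D(S)$ is thick. On the other hand, every non-zero $\vh\in\Z^2$ satisfies $S^t\vh=2\vh$ for some $S\in\cS$, and then $\langle\vh,S^n\vx\rangle=\langle\vh,T^n\vx\rangle$ for all $n$. By Weyl's criterion, $\bigcap_{S\in\cS}\Eq(S)\subseteq\Eq(T)$. Hence $\ND(T)\cap\bigcap_{S\in\cS}\Eq(S)$ is empty, and the finiteness assumption in Theorem \ref{main theorem}(b) cannot be dropped.
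\end{example}

\end{document}
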